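# Sorting with stacks, queues and deques in parallel: a complexity dichotomy

Claude

*Autonomous unpublished manuscript*

This article determines, for every fixed network of stacks, queues, input-restricted deques and deques in parallel, the complexity of deciding whether it sorts a given permutation. Parallel networks go back to Even and Itai [10], Tarjan [19] and Pratt [15], but little is known when different devices are mixed. We prove that three stacks together with any fixed number of queues give a polynomial problem. So do a deque and one queue, whereas a deque and two queues give an NP-complete problem. We also settle the complexity of $s$-stack $q$-queue layouts of graphs with a given vertex order, for all fixed $s$ and $q$. The algorithms adapt the method that Pierrot and Rossin [14] introduced for two stacks in series.

## 1 Notations and definitions

A *device* is a linear list with two ends $L$ and $R$. An element that enters at end $E$ and leaves at end $E'$ uses the *mode* $EE'$. We consider four devices. Following [5], an input-restricted deque is called a *rique*.

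| device | allowed modes |
|---|---|
| stack | $LL$ |
| queue | $LR$ |
| rique | $LL,\ LR$ |
| deque | $LL,\ RR,\ LR,\ RL$ |

The modes $LL$ and $RR$ are *turning* modes, and the other two are *through* modes. Modes of different devices are regarded as distinct.

A *network* $\mathcal N$ consists of $s$ stacks, $q$ queues, $r$ riques and $d$ deques. We write
$$w=s+r+2d,\qquad m=q+r+d$$
for its number of turning modes and its number of devices other than stacks. A move sends the next input element to a device, or an element of a device to the output. The problem $\mathrm{Sort}(\mathcal N)$ asks whether a given permutation can be output in increasing order. The network is always fixed.

We record a sorting by joining the entry of each element to its exit.

**Definition 1.** An *ordered matching* is a set of $n$ *arcs* $a=(a^-,a^+)$, with $a^-<a^+$, whose endpoints are the *points* $1,\dots,2n$. The arc $a$ *opens* at $a^-$, *closes* at $a^+$, and *covers* the points strictly in between.

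*Time* $t\in\{0,\dots,2n\}$ is the moment between points $t$ and $t+1$. The set of arcs *open* at time $t$ is $O_t=\{a: a^-\le t<a^+\}$.

Two arcs *overlap* if they are open at a common time. If $a^-<b^-$, this means that they *cross* ($b^-<a^+<b^+$) or that $b$ is *nested* in $a$ ($b^+<a^+$).

A *$k$-twist* is a set of $k$ pairwise crossing arcs, and a *$k$-rainbow* is a set of $k$ pairwise nested arcs. A *thick twist* is a sequence of rainbows $P_1,\dots,P_k$ such that, for $i<j$, each arc of $P_i$ opens before and crosses each arc of $P_j$. It is a *$(k,\ell)$-twist* if every $P_i$ has $\ell$ arcs. Its *centre* is the gap between its last opening and its first closing.

For example, $231$ can be sorted by a rique along the matching $2^-3^-1^-1^+2^+3^+$, with mode $LR$ for $2$ and $3$ and mode $LL$ for $1$.

Queues alone give a polynomial problem [10, 19]. So do two stacks, or a single deque [17, 8]. For $s$ stacks the problem amounts to $s$-colouring circle graphs [10], which is NP-complete for $s\ge4$ [21]. For $s=3$, the algorithm announced in [22] was found to be flawed [3], and the best published bound we know is $n^{O(\log n)}$ [9].

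Mixtures of stacks and queues have been studied as layouts of ordered graphs. The problem is polynomial for $s+q\le2$ [1] and NP-complete for $s\ge4$ [7]. To our knowledge, all other cases with $s,q\ge1$ were open, as were the small networks in which a deque has a companion. A sentence in Section 4 of the arXiv version of [12] lists $s\ge2$, $q\ge1$ as known to be NP-hard for ordered graphs. However, the hardness theorem for two stacks and one queue in [7] concerns the problem in which the vertex order is free, so it does not conflict with our results.

The idea we take from [14] is to observe a sorting only at well-chosen times, ignore the elements that do not move between these times, and show that the rest has polynomially many relevant configurations. Sortability then becomes a question of accessibility between configurations. In [14] the times are given by the right-to-left minima. Here they depend on the unknown sorting, and the main work is to prove that suitable times exist.

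Section 2 gives the structural results. Section 3 derives the algorithms and Section 4 the hardness results. Section 5 assembles the classification and extends it to ordered graphs.

## 2 General results on parallel sorting

### 2.1 Basic results

**Definition 2.** An assignment of modes to the arcs of an ordered matching is *valid* if the following conditions hold.

- **(V1)** Two crossing arcs never have the same turning mode.
- **(V2)** Two overlapping through arcs of the same device cross and have the same mode.
- **(V3)** A point where a through arc enters or leaves a device at end $E$ is not covered by an arc of mode $EE$ of that device.

The problem $\mathrm{Assign}(\mathcal N)$ asks whether a given ordered matching has a valid assignment.

Each condition involves only two overlapping arcs. The next two lemmas are standard in substance (compare [2, 10, 17]).

**Lemma 3.** *An assignment can be executed by the devices if and only if it is valid. In a valid assignment, an arc nested in another arc of the same device is turning.*

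*Proof.* Let $a,b$ use the same device, with $a^-<b^-<a^+$. While both are present, $b$ lies on the side of $a$ by which $b$ entered. An element can leave exactly when no other element lies on its exit side. Hence execution is possible if and only if every such pair satisfies two rules:

- if $b$ is nested in $a$, then $b$ is turning;
- if they cross, the exit end of $a$ differs from the entry end of $b$.

For two turning arcs this is (V1), and for two through arcs it is (V2).

If $a$ is through and $b$ has mode $EE$, the rules fail exactly when $b$ covers $a^+$ and $a$ leaves at $E$. If $a$ has mode $EE$ and $b$ is through, they hold exactly when $b$ enters at the other end, hence leaves at $E$, and $a$ does not cover $b^+$. In both cases this is (V3). ∎

**Lemma 4.** *$\mathrm{Sort}(\mathcal N)$ reduces in polynomial time to $\mathrm{Assign}(\mathcal N)$. If $w\ge1$, the converse holds too.*

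*Proof.* Let $M(\sigma)$ be the matching in which the elements enter in the order of $\sigma$ and leave in increasing order, each as early as possible. Two arcs that overlap in $M(\sigma)$ overlap in every sorting of $\sigma$. Whether they cross or nest depends only on the entry and exit orders. So the modes of any sorting are valid for $M(\sigma)$. By Lemma 3, $\sigma$ is sortable if and only if $M(\sigma)$ has a valid assignment.

Conversely, given a matching, insert an arc with consecutive endpoints immediately before each closing. The new arcs can take any turning mode, so the answer is unchanged. Number all arcs in closing order, and read the numbers in opening order to obtain $\sigma$. Just before any opening, the next arc to close is a new arc that has not yet opened. No exit can therefore occur earlier, and the enlarged matching is $M(\sigma)$. ∎

Let $X\subseteq O_t$. Call $Z\subseteq X$ *admissible in $X$* if $Z$ contains no $(m+1)$-rainbow and $X\setminus Z$ contains no $4$-twist. When $w\le3$, the through arcs of $X$ form an admissible set, by (V1) and (V2). The following is the sparse–dense argument of Feder, Hell, Klein and Motwani [11].

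**Lemma 5.** *At most $(n+1)^{6m}$ sets are admissible in $X$, and they can be listed in polynomial time.*

*Proof.* Let $Z,Z'$ be admissible. The arcs of $Z\setminus Z'$ pairwise overlap, and they contain neither an $(m+1)$-rainbow nor a $4$-twist. The Erdős–Szekeres theorem gives $|Z\setminus Z'|\le3m$, and likewise $|Z'\setminus Z|\le3m$. This proves the bound.

Admissibility is preserved by restriction. We can thus list the sets by adding the arcs of $X$ one at a time and testing both extensions of each set found so far. ∎

### 2.2 From time $x$ to time $y$

The turning arcs open at a given time may still receive their modes in exponentially many ways, as a rainbow shows. We therefore look only at the arcs that enter or leave during a period, and we choose the periods carefully.

In this subsection we fix a set of arcs on the points $1,\dots,2n$, possibly leaving some points unused. It has a *proper colouring* with three colours, meaning that crossing arcs have different colours. A set is *monochromatic* if it uses at most one colour.

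For times $x<y$, the *period* $I=(x,y]$ is the set of points $x+1,\dots,y$. Its *bounds* are $x$ and $y$, and a time $z$ is *inside* it if $x<z<y$. A time $t$ *separates* two points $p<p'$ if $p\le t<p'$.

Let $\partial I$ be the set of arcs with exactly one endpoint in $I$. This endpoint is the *inner* end, and the other is the *outer* end. Order the points outside $I$ as
$$x,\ x-1,\ \dots,\ 1,\ 2n,\ 2n-1,\ \dots,\ y+1 .$$
Two arcs of $\partial I$ cross exactly when the one with the earlier inner end has the later outer end in this *outer order*.

Arrange the times $1,\dots,2n-1$ in a fixed binary search tree with at most $h=\lceil\log_2 2n\rceil$ levels. Let $A(t)$ consist of $t$ and its ancestors, and put $A(0)=A(2n)=\varnothing$. Thus $|A(t)|\le h$. A node and its descendants form an interval. Every nonempty interval of nodes has a *highest* element, which is an ancestor of all the others.

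**Definition 6.** A *ruler* is a set of nodes closed under taking ancestors. A ruler $T$ *describes* $F\subseteq\partial I$ if, for any two arcs of $F$ of different colours, some element of $T$ separates their inner ends or separates their outer ends.

We write $\kappa(F)$ for the least size of a ruler describing $F$. The period $I$ is *simple* if $\kappa(\partial I)\le19h$.

**Lemma 7.** *Given an uncoloured set $F\subseteq\partial I$, its proper colourings with $\kappa(F)\le19h$ can be listed in polynomial time.*

*Proof.* A nonempty ruler is encoded by two bits per node in preorder, telling which children belong to it. So there are at most $4^{19h}+1$ rulers to consider.

Fix such a ruler $T$. Put two arcs in the same class if $T$ separates neither their inner nor their outer ends. A colouring described by $T$ is constant on classes.

In a proper colouring, list the arcs of one colour by increasing inner end. Their outer ends then follow the outer order. Each change of class along the list is caused by passing an element of $T$, or by the outer end switching from the left of $I$ to its right. Each cause occurs at most once, so a colour meets at most $|T|+2$ classes.

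We may therefore discard $T$ if it has more than $3|T|+6$ classes. Otherwise we try the at most $3^{57h+6}$ colourings of the classes and keep the proper ones. As $h=O(\log n)$, this takes polynomial time. ∎

The next lemma says that $\kappa$ is almost additive when a period is cut in two.

**Lemma 8.** *Let $F\subseteq\partial I$ with $I=(x,y]$, and let $z$ be inside $I$. Let $F_1$ and $F_2$ be the sets of arcs of $F$ with inner end in $I_1=(x,z]$ and in $I_2=(z,y]$ respectively. Then*
$$\kappa(F)-h\ \le\ \kappa(F_1)+\kappa(F_2)\ \le\ \kappa(F)+8h .$$

*Proof.* For the first inequality, take the union of $A(z)$ with rulers for $F_1$ and $F_2$.

For the second, let $U$ be the longest initial segment of the outer order such that the arcs of $F_2$ ending in $U$ are monochromatic. Let $V$ be the set of remaining points outside $I$.

The arcs of $F_1$ ending in $V$ are monochromatic. Indeed, if $V$ is nonempty, its first point $v$ is an end of an arc of $F_2$, and the arcs of $F_2$ ending in $U\cup\{v\}$ use two colours. An arc of $F_1$ ending in $V$ crosses all of them, so it has the third colour.

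There is a time $u$, not inside $I$, such that $B=\{x,y,z,u\}$ cuts the points into periods, called *pieces*, each contained in one of $I_1,I_2,U,V$. Let $T$ be a smallest ruler describing $F$. Define $T_1$ as the union of

- the sets $A(b)$ for $b\in B$, and
- the elements of $T$ inside a piece contained in $I_1\cup U$.

Define $T_2$ in the same way with $I_2\cup V$. Then $|T_1|+|T_2|\le|T|+8h$.

Both sets are rulers. Suppose that $t$ is inside a piece and that its ancestor $t'$ is not inside that piece. Some $b\in B$ lies between $t$ and $t'$ or equals $t'$, and then $t'\in A(b)$.

Now take two arcs of $F_1$ of different colours. If their outer ends lie in different pieces, an element of $B$ separates them. Otherwise their common piece is contained in $U$, by the property of $V$. An element of $T$ separating their inner or outer ends is then inside $I_1$ or inside that piece, so it belongs to $T_1$.

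Hence $T_1$ describes $F_1$. Exchanging the roles of $U$ and $V$ shows that $T_2$ describes $F_2$. ∎

Cutting a period also cuts some arcs that lie entirely within it. We control them with the halving argument of E S, Ganian, Lokshtanov and Surianarayanan [9], run along our fixed tree.

**Lemma 9.** *Let $E$ be a set of arcs and $J$ a period with at least two points. Suppose that the arcs of $E$ covering all of $J$ are monochromatic. Then $\kappa(E\cap O_z)\le3h$ for some time $z$ inside $J$, where the openings are taken as inner ends (or, equivalently, the closings).*

*Proof.* Put $J_0=J$. While $J_i$ has at least two points, let $z_i$ be the highest time inside it. It cuts $J_i$ into a left part $J'$ and a right part $J''$.

Let $X$ be the set of arcs of $E$ opening before $J_i$ and closing in $J''$. Let $Y$ be the set of those opening in $J'$ and closing after $J_i$. Each arc of $X$ crosses each arc of $Y$. There are only three colours, so $X$ or $Y$ is monochromatic. Set $J_{i+1}=J'$ if $X$ is monochromatic, and $J_{i+1}=J''$ otherwise. In both cases, the arcs of $E$ covering all of $J_{i+1}$ but not all of $J_i$ are monochromatic.

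The process ends with $J_k=\{p\}$. Put $z=z_{k-1}$, which is a bound of $J_k$. Each $z_{i+1}$ is a descendant of $z_i$, so $A(z)$ contains every $z_i$. Let $T$ be the union of $A(z)$ and the sets $A(b)$ for the two bounds $b$ of $J$.

Consider two distinct arcs of $E\cap O_z$ such that $T$ separates neither their openings nor their closings. Since $T$ separates $p$ from every other point, neither arc has $p$ as an endpoint, so both cover $p$. They cover the same periods $J_i$, and therefore have the same colour. ∎

We now cut a period so as to share its description between the two parts. This is analogous to the balancing of a boundary in the construction of tree decompositions [16].

**Theorem 10.** *Every simple period with at least two points can be cut into two simple periods.*

*Proof.* Let $I=(x,y]$ and $F=\partial I$, and let $E$ be the set of arcs with both ends in $I$. For $z$ inside $I$, use the notation of Lemma 8. Then $\partial I_i=F_i\cup(E\cap O_z)$ for $i=1,2$. The outer ends of these two sets are separated by $x$ or $y$, so
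$$\kappa(\partial I_i)\le\kappa(F_i)+\kappa(E\cap O_z)+2h. \tag{1}$$

If $\kappa(F)\le17h$, take $z=x+1$. Then $E\cap O_z$ has at most one arc and $\kappa(F_i)\le\kappa(F)$, so (1) gives the result.

Otherwise, list $F$ by increasing inner end and divide it into maximal monochromatic runs $R_1,\dots,R_k$. By Lemma 8, appending a run increases $\kappa$ by at most $h$. Hence some $j<k$ satisfies
$$13h\le\kappa(R_1\cup\dots\cup R_j)\le14h .$$

Let $a$ be the last arc of $R_j$ and $b$ the first arc of $R_{j+1}$. Let $J$ be the period whose first and last points are their inner ends. An arc of $E$ covering all of $J$ crosses both $a$ and $b$, so it has the third colour. Lemma 9 gives $z$ inside $J$ with $\kappa(E\cap O_z)\le3h$.

For this $z$ we have $F_1=R_1\cup\dots\cup R_j$. Lemma 8 gives $\kappa(F_2)\le19h+8h-13h=14h$. By (1), $\kappa(\partial I_i)\le14h+3h+2h=19h$ for both $i$. ∎

## 3 Polynomial algorithms

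### 3.1 The sorting graph

A naive algorithm would compute all configurations at each time, and there can be exponentially many. Instead we keep a graph that remembers the open through arcs, but forgets which turning mode each other arc has. Theorem 10 will restore the missing information. We borrow the name of this graph from [14], although its levels are times here and blocks there.

**Definition 11.** A *sorting graph* for an ordered matching is a directed graph with levels $0,\dots,2n$. Each vertex $v$ of level $t$ carries a set $Z(v)\subseteq O_t$. Each edge $v\to v'$ goes from a level $t-1$ to level $t$ and has a label in $\{0,1,2,3\}$. If $a$ is the arc with endpoint $t$, we require that

- $Z(v)$ and $Z(v')$ agree outside $a$, and
- $a\in Z(v)\cup Z(v')$ exactly when the label is $0$.

A path from level $0$ to level $2n$ gives a label to each point. It is *coherent* if both ends of each arc get the same label, and crossing arcs never get the same nonzero label.

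Let $v,v'$ have levels $x<y$, and let $I=(x,y]$. A *candidate* is a triple $(v,v',c)$ where $c:\partial I\to\{0,1,2,3\}$ satisfies two conditions. It vanishes exactly on the arcs belonging to $Z(v)\cup Z(v')$, and on the other arcs it is one of the proper colourings listed by Lemma 7.

> **Algorithm 1: hasCoherentPath**
>
> Process the candidates $(v,v',c)$ by increasing length of their period.
>
> 1. If the period is a single point, an endpoint of the arc $a$, accept the candidate when there is an edge $v\to v'$ labelled $c(a)$.
> 2. Otherwise, accept it when there are accepted candidates $(v,v'',c_1)$ and $(v'',v',c_2)$ such that any two of $c,c_1,c_2$ agree wherever both are defined.
>
> Return **true** if and only if a candidate with period $(0,2n]$ is accepted.

**Theorem 12.** *Algorithm 1 decides whether a sorting graph has a coherent path, in time polynomial in $n$ and the size of the graph.*

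*Proof.* By Lemma 7 there are polynomially many candidates, which gives the time bound.

Suppose that a coherent path exists. Its nonzero labels properly colour a subset of the arcs, and the period $(0,2n]$ is simple for this colouring. Apply Theorem 10 repeatedly until only single points remain. Each period obtained, with the vertices of the path at its bounds and the labels of the path, gives a candidate. These candidates are all accepted, by induction on length.

Conversely, suppose that the algorithm returns true. The acceptances form a binary tree of periods, whose leaves give a path from level $0$ to level $2n$.

For an arc $a$, consider the smallest period of the tree containing both its ends. The two children agree on $a$, and this value is passed down to the two leaves $\{a^-\}$ and $\{a^+\}$. So both ends get the same label.

Let $a,b$ cross. Take a minimal period of the tree containing both ends of one of them, say $a$. It also contains an end of $b$. Let $I'$ be the child containing that end. By minimality, $a$ and $b$ both belong to $\partial I'$. The colouring in a candidate is proper, so they do not share a nonzero label. ∎

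### 3.2 Case of no deque, or of a deque and a stack

We allow each arc to come with a *list* of permitted modes, which will be needed in the next case.

**Lemma 13.** *Suppose that $d=0$ and $s+r\le3$, or that $\mathcal N$ is a deque and a stack. Then $\mathrm{Assign}(\mathcal N)$ is polynomial, even with lists.*

*Proof.* Number the turning modes $1,\dots,w$. A vertex of level $t$ consists of

- a set $Z$ admissible in $O_t$,
- a counter in $\{0,\dots,n\}$ for each turning mode, and
- for each device other than a stack, the last through arc sent to it, if any, and its mode.

Level $0$ has one vertex, with zero counters and no arcs. Let $a$ be the arc with endpoint $t$. There are three kinds of edges into level $t$.

1. *Label $j\ge1$.* Mode $j$ must be in the list of $a$, and $a\notin Z$. Counter $j$ increases by one if $t=a^-$ and decreases by one if $t=a^+$.

2. *Label $0$, with $t=a^-$.* Choose a through mode in the list of $a$. If the last through arc of that device is still open, it must close before $a$ and have the chosen mode. If the entry end has a turning mode, its counter must be zero. Add $a$ to $Z$ and record it as the last through arc of the device.

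3. *Label $0$, with $t=a^+$.* We require $a\in Z$ and remove it. If there is a deque, the counter of the exit end of its recorded mode must be zero.

By Lemma 5, this sorting graph has size $n^{O(m+1)}$ and can be built in polynomial time. Every valid assignment respecting the lists gives a coherent path.

Conversely, a coherent path assigns a permitted mode to each arc and satisfies (V1). Along it, the counters equal the numbers of open arcs in each turning mode.

By rule 2, the through arcs of a device close in the order in which they open. If two of them overlap, so do all consecutive ones between them, and hence they have the same mode. This is (V2).

Rule 2 also gives (V3) at openings. If $d=0$, no through arc leaves at an end that has a turning mode. For a deque and a stack, all through arcs use the deque, and a closing one has the recorded mode. So rule 3 gives (V3) at closings.

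Theorem 12 concludes the proof. ∎

### 3.3 Case of a deque and a queue

Now the set $Z$ no longer tells which through arcs use the deque. Call these arcs *transit arcs*. In a valid assignment, at most two pairs of a $(k,2)$-twist contain a turning arc, by (V1). By (V2), each other pair is *full*: it consists of one queue arc and one transit arc. The choices in different full pairs can be independent, so we need other observation times.

A time $t$ is *thin* if $O_t$ contains no $(10,2)$-twist. The *checkpoints* of a valid assignment are $0$, $2n$, and the thin times $t$ such that point $t$ is an endpoint of a transit arc. The *configuration* at time $t$ is the restriction of the assignment to $O_t$. A valid assignment is *saturated* if it has as many queue arcs as possible.

We use two known facts. For fixed $k$, a graph with no induced matching of $k$ edges has polynomially many maximal independent sets [4]. The maximal independent sets of any graph can be listed with polynomial delay [20].

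**Lemma 14.** *For each thin time $t$, one can compute in polynomial time a set $\mathcal C_t$ containing the configuration at $t$ of every saturated assignment for which $t$ is a checkpoint.*

*Proof.* At times $0$ and $2n$ the configuration is empty. For another $t$, let $a$ be the last queue arc closed by time $t$, and $b$ the first queue arc opening after time $t$. Either may be absent. We try all possibilities for $a$ and $b$.

Queue arcs open and close in the same order. So an arc of $O_t$ forms a nested pair with a queue arc outside $O_t$ exactly when $a$ or $b$ is nested in it. Let $X$ be the set of the other arcs of $O_t$, and join two arcs of $X$ when they are nested.

The open queue arcs form an independent set of this graph. This set is maximal, since otherwise one more arc could be moved to the queue.

An arc crossing both arcs of a nested pair opens before both or after both. Hence an induced matching of ten edges would give a $(10,2)$-twist. As $t$ is thin, we can list all possibilities for the open queue arcs in polynomial time.

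Among the remaining open arcs, the transit arcs form an admissible set, which we enumerate by Lemma 5. They have a common mode by (V2). The open turning arcs all cover point $t$, so they have a common mode by (V3). Only four choices remain. ∎

An arc is *interior* to a period if both its ends lie in that period. It is *buried* if it is nested in all six arcs of some $(3,2)$-twist. The second notion does not depend on the assignment.

**Lemma 15.** *Let $x<y$ be consecutive checkpoints of a valid assignment. The arcs interior to $(x,y]$ satisfy one of the following conditions.*

- **(A)** *None is a transit arc.*
- **(B)** *For some through mode $\delta$ of the deque, each buried arc is turning, and each other arc has mode $\delta$ or uses the queue.*

*Proof.* Suppose that (A) fails. Then some endpoint $e$ of a transit arc satisfies $x<e<y$. No such time $e$ is thin.

We first show that $O_t$ contains a $(6,2)$-twist whenever $x\le t\le y$. Choose such an $e$ closest to $t$, and a $(10,2)$-twist $P_1,\dots,P_{10}$ in $O_e$. At most one point between times $e$ and $t$ is an endpoint of a transit arc.

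Suppose that $e\le t$ and that an arc of $P_5,\dots,P_{10}$ has closed by time $t$. Then all arcs of $P_1,\dots,P_4$ close in $(e,t]$. At least two of them are transit arcs, a contradiction. So $P_5,\dots,P_{10}$ are open at $t$. Symmetrically, if $t<e$ then $P_1,\dots,P_6$ are open at $t$.

In particular, at least four transit arcs are open at each time from $x$ to $y$. Two consecutive times share one of them. By (V2), all these arcs have the same mode, which we may take to be $\delta=LR$ by symmetry.

A buried arc is nested in a full pair, so it is turning by Lemma 3. It remains to show that every interior turning arc $b$ is buried.

If $b$ has mode $LL$, it covers no opening of a transit arc, by (V3). Take a $(6,2)$-twist open at time $b^+$. One of its last three pairs is full, and the transit arc of that pair opens before $b$. Hence $b$ is nested in the first three pairs.

If $b$ has mode $RR$, it covers no closing of a transit arc. Take a $(6,2)$-twist open at time $b^--1$. One of its first three pairs is full, and the transit arc of that pair closes after $b$. Hence $b$ is nested in the last three pairs. ∎

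**Lemma 16.** *For a deque and a queue, $\mathrm{Assign}(\mathcal N)$ is polynomial.*

*Proof.* Consider the pairs $(t,C)$ with $t$ thin and $C\in\mathcal C_t$. For $x<y$, declare $(y,C')$ *accessible* from $(x,C)$ if the arcs of $O_x\cup O_y$ and the arcs interior to $(x,y]$ have a valid assignment that extends $C$ and $C'$ and satisfies (A) or (B).

To test this, first check that $C$ and $C'$ agree on common arcs and are valid together. Then remove from each interior arc the modes that conflict with $C$ or $C'$.

- Under (A), what remains is an instance with lists for two stacks and one queue. Lemma 13 solves it.
- Under (B), fix $\delta$. Each arc has at most two possible modes and all constraints are on pairs, so this is an instance of 2-SAT.

We answer yes if a chain of accessible pairs leads from $(0,\varnothing)$ to $(2n,\varnothing)$. By Lemmas 14 and 15, a saturated assignment gives such a chain.

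Conversely, the assignments along a chain agree on the arcs open at their common times, so they define one global assignment. Two overlapping arcs are open at a time belonging to some step of the chain, and that step checks them against each other. So the global assignment is valid. ∎

## 4 Hard networks

### 4.1 Four turning modes, and additional queues

For every fixed $k\ge4$, it is NP-complete to decide whether a circle graph is $k$-colourable [21]. A chord diagram of a circle graph can be computed in polynomial time [18]. So it is also NP-complete to decide whether an ordered matching has a proper $k$-colouring.

**Lemma 17.** *If $w\ge4$, then $\mathrm{Assign}(\mathcal N)$ is NP-hard.*

*Proof.* Form a thick twist from $w$ *large* rainbows of $m+1$ arcs and one *small* rainbow of $m$ arcs. Place the small one after the first $d$ large ones. Insert a given matching $M$ at the centre.

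In a valid assignment, each large rainbow contains a turning arc, by (V2). By (V1), these arcs use all turning modes. The small rainbow therefore consists of through arcs, one in each device other than a stack. By Lemma 3 all arcs of $M$ are turning, and their modes form a proper $w$-colouring.

Conversely, let $M$ be properly coloured by the turning modes. Give the first $d$ large rainbows the $d$ modes $RR$, and give the other large rainbows the modes $LL$, one mode per rainbow. Send the arcs of the small rainbow through distinct devices in mode $LR$. Among turning arcs, only those of mode $RR$ cover their openings, and only those of mode $LL$ cover their closings. The assignment is valid. ∎

For ordered graphs with stacks and queues only, the next statement is in [7].

**Lemma 18.** *Let $w\ge1$, and let $\mathcal N'$ be $\mathcal N$ with one more queue. Then $\mathrm{Assign}(\mathcal N)$ reduces to $\mathrm{Assign}(\mathcal N')$.*

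*Proof.* Put a $(w,m+2)$-twist before the given matching $M$. Add an arc $e$ that opens at its centre and closes after $M$.

As above, the twist uses all turning modes. By (V1) and (V3), the arc $e$ must use a queue, and no arc of $M$ can use that queue. Conversely, a valid assignment of $M$ extends by giving each rainbow its own turning mode and sending $e$ to the new queue. ∎

### 4.2 A deque with a little help

Three networks remain to be treated.

| network | devices | $w$ | $m$ |
|---|---|---|---|
| $\mathcal N_1$ | a deque and two queues | 2 | 3 |
| $\mathcal N_2$ | a deque, a queue and a stack | 3 | 2 |
| $\mathcal N_3$ | a deque and a rique | 3 | 2 |

Through arcs will act as a tape carrying truth values, and short turning arcs will test these values. We write matchings as words in their endpoints.

Consider words $W_1,\dots,W_H$, called *rows*, involving two kinds of arcs. A *local arc* has both ends in one row. A *tape arc* opens in a row and closes in the next one. The tape arcs are partitioned into *cells*. A cell is an $m$-rainbow or, for $\mathcal N_3$ only, a single arc. Arcs of different cells are never nested.

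Let $\Pi_0,\dots,\Pi_H$ be new $(4,m)$-twists. Write $\Pi_k^-$ and $\Pi_k^+$ for the words of their openings and closings. The *framed matching* is
$$\Pi_0^-\ \big(W_1\,\Pi_1^-\,\Pi_0^+\big)\ \big(W_2\,\Pi_2^-\,\Pi_1^+\big)\cdots\big(W_H\,\Pi_H^-\,\Pi_{H-1}^+\big)\ \Pi_H^+ .$$
For $\mathcal N_2$, we also enclose each parenthesised factor in its own $3$-rainbow, called a *guard*.

A *selection* is a set of tape arcs containing exactly one arc of each cell of size $m$. A *completion* of a selection gives turning modes to the local arcs so that

- crossing local arcs have different modes,
- no local arc in mode $LL$ of the deque covers the opening of a selected arc,
- no local arc in mode $RR$ covers the closing of a selected arc, and
- for $\mathcal N_3$, no local arc in the rique covers the opening of an unselected tape arc.

**Lemma 19.** *The framed matching has a valid assignment if and only if some selection has a completion.*

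*Proof.* Take a selection and a completion. Send the selected arcs through the deque in mode $LR$. Send the other arcs of each cell through distinct remaining devices. Treat each rainbow of each $\Pi_k$ like a cell, with an arbitrary selected arc, and put the guards in the stack.

Through arcs of different cells or rainbows are never nested, which gives (V2). Guards cross neither each other nor local arcs. So (V1) and (V3) follow from the definition of a completion.

Conversely, take a valid assignment. Since $w\le3$, some rainbow of each $\Pi_k$ has no turning arc. It therefore has one through arc in every device other than a stack. Let $\pi_k$ be its arc in the deque. Consecutive arcs $\pi_k$ overlap, so they all have the same mode. By symmetry of the deque, assume that it is $LR$.

A local arc of $W_k$ is nested in all arcs of $\Pi_{k-1}$. It is therefore turning, by Lemma 3.

A tape arc $a$ opening in $W_k$ covers $\Pi_k^-$ and $\Pi_{k-1}^+$. By (V3), it cannot be a turning arc of the deque or of the rique. For $\mathcal N_2$, the guard around $W_k$ contains a turning arc, since $m=2$. That arc covers the same points, so it uses the stack. It crosses $a$, so $a$ does not use the stack.

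Thus every tape arc is through. By (V2), each cell of size $m$ has exactly one arc in the deque. Every tape arc in the deque overlaps some $\pi_k$, so it has mode $LR$. These arcs form a selection, and the modes of the local arcs complete it. ∎

We now define the gadgets. Write $[W]_k$ for the word $W$ placed at the centre of a new $k$-twist of local arcs. In the gadgets, $LL$ always denotes the mode of the deque.

**Wire cells and pins.** A *wire cell* is a cell of size $m$ whose outer and inner arcs are called *partners*. The partner of $x$ is written $\bar x$. The middle arc of a wire cell in $\mathcal N_1$, and every single-arc cell in $\mathcal N_3$, are called *idle*. The closing of an idle arc $e$ is always written as the *pin* $[e^+]_w$.

**Forks and copies.** A *fork* replaces the closing $x^+$ of a tape arc by
$$y^-\ e^-\ \big[\,\bar y^-\ z^-\ x^+\ \bar u^-\,\big]_\beta\ f^-\ u^- .$$
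Here $\beta=2$ for $\mathcal N_2$ and $\beta=1$ otherwise. The fork opens two wire cells $(y,e,\bar y)$ and $(\bar u,f,u)$, listed from outer to inner arc, and a single-arc cell $(z)$. The arcs $e,f$ are present only for $\mathcal N_1$, and $z$ only for $\mathcal N_3$. The *outputs* are $y$ and $u$.

A *copy* is a fork without the cell $(\bar u,f,u)$. Its only output is $y$.

**Clauses.** Let $x_1,x_2,x_3$ be outputs of three consecutive copies, with no other cell opened between them. Their closings form a factor $x_1^+\,U_1\,x_2^+\,U_2\,x_3^+$, where $U_i$ consists of $\bar x_{i+1}^+$ and possibly a pin.

For $\mathcal N_1$, the *clause gadget* replaces each $x_i^+$ by $[x_i^+\,c_i^-]_1$. Here $(c_1,c_2,c_3)$ is a new cell with no idle arc.

For $\mathcal N_2$ and $\mathcal N_3$, it replaces the whole factor by
$$p_1^-\ x_1^+\,U_1\ g^-\,p_2^-\,p_1^+\,p_3^-\ x_2^+\,U_2\ p_2^+\,p_4^-\,p_3^+\,g^+\ x_3^+\ p_4^+ ,$$
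where $p_1,p_2,p_3,p_4,g$ are local arcs.

Local arcs of different gadgets will never cross, so each gadget can be completed separately.

**Lemma 20.** *A pin can be completed if and only if its idle arc is unselected. If all idle arcs are unselected, then:*

1. *A fork or copy on $x$ can be completed if and only if $x$ is unselected or all outputs are selected.*
2. *A clause gadget can be completed if and only if $x_1,x_2,x_3$ are not all selected. For $\mathcal N_1$, this is for a suitable choice in the cell $(c_1,c_2,c_3)$.*

*Proof.* The arcs of a pin use all turning modes, including $RR$, and cover no tape endpoint other than the idle closing. This proves the first claim. When idle arcs are unselected, exactly one of two partners is selected.

In a fork or copy, the twist needs one of $LL$ and $RR$, and one suffices. For $\mathcal N_1$ these are the only turning modes. For $\mathcal N_2$, only one of its two arcs can use the stack. For $\mathcal N_3$, the opening $z^-$ excludes the rique.

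The mode $RR$ is available exactly when $x$ is unselected. The mode $LL$ is available exactly when the partners of all outputs are unselected. This proves (1).

For $\mathcal N_1$, the $i$th local arc of a clause gadget has an available mode unless $x_i$ and $c_i$ are both selected. Exactly one $c_i$ is selected, which gives (2).

For $\mathcal N_2$ and $\mathcal N_3$, the crossings of $p_1,p_2,p_3,p_4,g$ form a $5$-cycle, in this order. Apart from idle closings, they cover the following tape endpoints.

| local arcs | covered tape endpoints |
|---|---|
| $p_1$ | $x_1^+,\ \bar x_2^+$ |
| $p_2,\ p_3,\ g$ | $x_2^+,\ \bar x_3^+$ |
| $p_4$ | $x_3^+$ |

If all $x_i$ are selected, none of the five arcs can use $RR$, and two modes cannot colour an odd cycle.

Otherwise, take the largest $i$ with $x_i$ unselected. Give $RR$ to $p_1$, $g$ or $p_4$, according as $i$ is $1$, $2$ or $3$. The other four arcs form a path and cover no tape opening. They can alternate between the two other turning modes. ∎

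We reduce from planar monotone 3-SAT, which is NP-complete [6]. An instance is a formula whose clauses have at most three literals, either all positive or all negative, together with a drawing without crossings. In the drawing, the variables $v_1,\dots,v_\nu$ are disjoint segments in this order on a horizontal line. Positive clauses are horizontal segments above the line, and negative clauses are horizontal segments below it. Each clause is joined to its variables by vertical legs.

**Lemma 21.** *$\mathrm{Assign}(\mathcal N_i)$ is NP-hard for $i=1,2,3$.*

*Proof.* We build the rows one after another. After each row, some of the tape arcs just opened are designated as *wires*. They are labelled by literals and listed in closing order.

To build the next row, first write the closings of the cells just opened. Take the cells in opening order, close each from its inner to its outer arc, and pin the idle arcs. Then perform at most one of the following operations.

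- *Create* a variable $v$: open a new wire cell between two gadgets, or in an otherwise empty row. Its inner and outer arcs become consecutive wires, labelled $v$ and $\neg v$.
- *Fork* a wire. The two outputs become consecutive wires with its label.
- *Drop* a wire, by leaving its closing unchanged.
- *Test* three consecutive wires with a clause gadget, which removes them from the list.

Every wire not involved is copied, and its output inherits the label. A test is always preceded by a row consisting only of copies, so the clause gadget applies. The openings of different cells never interleave, and cells close in opening order. Hence arcs of different cells are never nested.

First create the variables, each in the middle of the current list, to obtain
$$v_1,\dots,v_\nu,\ \neg v_\nu,\dots,\neg v_1 .$$
Then fork or drop wires until there is one for each leg of the drawing. The list now gives the upper legs from left to right, followed by the lower legs from right to left.

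The clauses form a noncrossing partition of this list. Such a partition always has a block of consecutive elements. Take one, fork its wires if it has fewer than three, and test it. Repeat until no wire remains, and add a last row closing the remaining cells. The framed matching has polynomial size.

Suppose that some selection has a completion. Exactly one of the two wires created for a variable is selected. Declare its label false. By Lemma 20(1), every wire with a false label is selected. By Lemma 20(2), every clause has a true literal.

Conversely, take a satisfying truth assignment. Select each wire if its label is false, and its partner otherwise. Leave idle arcs unselected. By Lemma 20, all gadgets can be completed, after a suitable choice in each cell $(c_1,c_2,c_3)$.

Lemma 19 finishes the proof. ∎

## 5 Complexity classification

**Theorem 22.** *Let $\mathcal N$ be a fixed parallel network of $s$ stacks, $q$ queues, $r$ riques and $d$ deques. Then $\mathrm{Sort}(\mathcal N)$ is solvable in polynomial time if*

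- *$d=0$ and $s+r\le3$, or*
- *$d=1$, $r=0$ and $s+q\le1$.*

*In every other case it is NP-complete.*

*Proof.* The problem is in NP, since a sorting has $2n$ moves. By Lemma 4 it suffices to consider $\mathrm{Assign}(\mathcal N)$.

The polynomial cases are given by Lemmas 13 and 16. A single deque is covered by Lemma 13, with lists that exclude the stack.

Take any other network. If $w\ge4$, Lemma 17 applies. Otherwise $d=1$ and $s+r\le1$, and there are three possibilities:

- $s=r=0$ and $q\ge2$;
- $s=1$ and $q\ge1$;
- $r=1$.

The network is then $\mathcal N_1$, $\mathcal N_2$ or $\mathcal N_3$ respectively, possibly with more queues. Lemmas 21 and 18 show that it is hard. ∎

We finally pass from matchings to simple graphs with a given vertex order. An *$s$-stack $q$-queue layout* partitions the edges into $s$ sets with no crossing pair and $q$ sets with no nested pair. Edges sharing a vertex neither cross nor nest. The *mixed page number* is the least possible value of $s+q$. We use the theorem of Heath and Rosenberg [13] that a set of edges fits in $q$ queues exactly when it contains no $(q+1)$-rainbow.

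**Theorem 23.** *For fixed $s\le3$ and $q\ge0$, one can decide in polynomial time whether an ordered graph has an $s$-stack $q$-queue layout. In particular, one can decide in polynomial time whether its mixed page number is at most $3$.*

*Proof.* Replace each vertex by consecutive points, one for each incident edge. Put first the edges going left, shortest first, and then the edges going right, longest first. Two arcs of the resulting matching cross exactly when the edges do. At any time, the open edges incident with a vertex all leave it on the same side. In this proof, rainbows always refer to the original graph.

Call $Z\subseteq O_t$ *good* if

1. $Z$ contains no $(q+1)$-rainbow,
2. $O_t\setminus Z$ contains no $4$-twist, and
3. at each vertex, among the incident edges of $O_t$ ordered by their other endpoint, those of $Z$ form at most $q$ intervals.

Take a layout with as many queue edges as possible. Let $v_1<v<v_2$ lie on the same side of a vertex $u$, with $uv_1$ and $uv_2$ in the same queue. An edge forming a nested pair with $uv$ also forms one with $uv_1$ or $uv_2$. So $uv$, if present, is not a stack edge, for otherwise it could be moved to that queue. The open queue edges are therefore good at every time.

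Let $Z,Z'$ be good at the same time. As in Lemma 5, each of $Z\setminus Z'$ and $Z'\setminus Z$ has at most $3q$ pairwise vertex-disjoint edges. Some set of at most $12q$ vertices thus meets all edges of both differences. Given $Z'$, the set $Z$ is determined by these vertices and at most $q$ intervals at each of them. Hence there are $n^{O(q^2)}$ good sets at each time.

Generate a sorting graph level by level, starting from the empty set. Its vertices are the good sets reached, and it has all edges with labels in $\{0,\dots,s\}$ allowed by Definition 11. The layout chosen above gives a coherent path.

Conversely, the nonzero labels of a coherent path give $s$ stacks. The edges labelled $0$ contain no $(q+1)$-rainbow, since a rainbow is entirely open at some time. They therefore fit in $q$ queues. Theorem 12 concludes the proof. ∎

The layout problem is NP-complete for $s\ge4$ and every $q$ [7, 21]. Deciding whether the mixed page number is at most $k$ is NP-complete for every $k\ge4$ [12]. Theorem 23 therefore completes both classifications.

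The degrees of our polynomials are large and grow with $q$, and we have not tried to reduce them. Networks containing both input-restricted and output-restricted deques are not covered here.
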